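\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{Kolmogorov's Uniform Limit Theorem\\ on Vapnik--Chervonenkis Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask for which classes of events the law of a sum of $n$ iid variables is close to an infinitely divisible law, whatever the distribution of the summands. On any abelian group, and for any translation-invariant class of Vapnik--Chervonenkis dimension $d$, we construct a shifted compound Poisson law with error at most $C(d)\,n^{-2/3}$. By Arak's lower bound for half-lines, the exponent is optimal. The proof uses no order, metric or convexity. It shows that, after smoothing, every distribution is equivalent to one that has almost all of its mass on boundedly many atoms. The theorem gives distribution-free approximations for all semialgebraic functions of sample moments. For symmetrized laws, the accompanying compound Poisson law has error at most $C(d)/n$.
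\end{abstract}

\section{Introduction}

The uniform limit theorem of Kolmogorov (1956) is the basic approximation result for sums of iid variables about which nothing is assumed. It states that the distribution function of the $n$-fold convolution of \textit{any} law on the line is within $Cn^{-1/5}$ of an infinitely divisible one. No moments and no domain of attraction are involved. After improvements by Prokhorov (1960) and Kolmogorov (1963), Arak (1981, 1982) proved that the worst-case error has exact order $n^{-2/3}$. The monograph of Arak and Zaitsev (1988) gives a full account.

These results concern \textit{half-lines}, and many events involving a sum have another form. A sample correlation exceeds a threshold when a sum of vectors in $\R^5$ falls in a curved, non-convex region. Events involving fractional parts, or the rank of a sum of random matrices, are further still from half-lines. One cannot simply admit all events, since Zaitsev (1991) showed that the theorem fails in total variation. This raises the question of which property of a class of events makes the theorem true.

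For the law of large numbers, distribution-free convergence is governed by the dimension of Vapnik and Chervonenkis (1971), or VC dimension. We bring this notion to Kolmogorov's problem, with three results. \textit{First}, we prove that the uniform limit theorem holds, with Arak's rate $n^{-2/3}$, on every translation-invariant class of finite VC dimension in every abelian group. The constant depends on the VC dimension alone. The proof does not use the one-dimensional theorem, and so it also gives a short proof of Arak's upper bound.

\textit{Second}, we obtain a structure theorem for arbitrary laws. Once it is convolved with a small power of itself, a law cannot be told apart, on the given class, from a law with all but $n^{-2/3}$ of its mass on boundedly many points.

\textit{Third}, we show how to transfer an approximation of this reduced law back to the original one. For this purpose we give a total variation approximation whose L\'evy measure contains a fixed proportion of the original summands.

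Two extensions follow. One covers every statistic that is a semialgebraic function of sample moments. The other concerns the law of a difference of two iid variables, for which the accompanying compound Poisson law attains the rate $n^{-1}$.

The nearest earlier results are the multivariate versions of Kolmogorov's theorem. Presman (1973) obtained the rate $n^{-1/3}$ for arbitrary laws on the orthants of $\R^q$. G\"otze and Zaitsev (2021), building on Arak (1980) and on Zaitsev's multivariate form of the method of triangular functions, treat symmetric laws and rare events on polyhedra with a bounded number of faces. Our main theorem goes beyond these results in three ways: (i) the events need not be polyhedral or convex; (ii) the group need not be a vector space; and (iii) the rate is the optimal $n^{-2/3}$, with no symmetry assumption.

Several of our tools come from elsewhere. Sets of bounded VC dimension in groups are studied by Alon, Fox and Zhao (2019), Sisask (2021), and Conant, Pillay and Terry (2022). They find almost-periods in finite groups or under a small doubling condition, neither of which is available here. We approximate convolutions by sampling, as in Maurey's method (Pisier, 1981) and in Croot and Sisask (2010). Maximal tuples without small integer relations are used in inverse Littlewood--Offord theory (Tao and Vu, 2009), and arithmetic structure already underlies Arak's proof. Presman (1983) proved the rate $n^{-2/3}$ in total variation for binomial laws, and our Lemma \ref{lem:multi} is a multinomial version of his result.

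Section \ref{sec:theory} states the main theorem, Section \ref{sec:construction} describes the approximating law, and Section \ref{sec:ext} gives the extensions. All proofs are in the Appendix.

\subsection*{Notation}
Throughout, $G$ is an abelian group with a $\sigma$-field for which subtraction is measurable. Products and powers of measures are convolutions. We write $\delta_x$ for the unit mass at $x$, and put $1=\delta_0$ and $\Delta_x=\delta_x-1$. For a finite signed measure $\mu$, the symbol $|\mu|$ denotes its total variation norm, $\check\mu(A)=\mu(-A)$, and $\mu(f)=\int f\,d\mu$. For a finite measure $\nu\geqslant0$,
\[
e(\nu)=\mathrm{e}^{-\nu(G)}\sum_{j\geqslant0}\nu^j/j!
\]
is the compound Poisson law with L\'evy measure $\nu$. It is not affected by the mass of $\nu$ at zero. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on the VC dimension $d$ and may change between occurrences.

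\section{Set-up and limit theory}\label{sec:theory}

Section \ref{sec:setup} formulates the problem and gives examples. Section \ref{sec:main} contains the assumptions and the theorem.

\subsection{Set-up and motivating examples}\label{sec:setup}
For a non-empty class $\A$ of measurable subsets of $G$, let
\[
\|\mu\|=\sup_{A\in\A}|\mu(A)|.
\]
Given a law $F$ and a sample size $n$, we seek a law $Q=\delta_b\,e(\nu)$ for which $\|F^n-Q\|$ is small. On a divisible group such as $\R^q$, the law $Q$ is infinitely divisible. On a general group it is a shift of an infinitely divisible law.

The VC dimension of $\A$ is the largest size of a set $T\subset G$ such that every subset of $T$ has the form $A\cap T$ with $A\in\A$. It is finite in each of the following examples.

\begin{example}[Tame sets]\label{ex:tame}
Let $G=\R^q$, and let $\A$ consist of the Boolean combinations of a bounded number of polynomial inequalities of bounded degree. More generally, $\A$ may consist of the translates of a family definable in an o-minimal expansion of the real field, which allows exponentials and logarithms. See van den Dries (1998, Chapter 5). \hfill$\blacklozenge$
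\end{example}

\begin{example}[Arithmetic sets]
Fix characters $\chi_1,\dots,\chi_q$ of $G$, and let $\A$ consist of the sets on which each $\chi_j$ lies in some arc. These include the Bohr sets with the given frequencies. For $G=\R$, intersecting them with intervals gives joint events for a sum and its fractional part. \hfill$\blacklozenge$
\end{example}

\begin{example}[Ranks of random matrices]
Let $G$ be the additive group of $q\times q$ matrices over a finite or countable field. Let $\A$ consist of the sets $\{x:\operatorname{rank}(x+y)\leqslant j\}$, for $y\in G$ and $j\leqslant q$. Each is cut out by boundedly many polynomial equations of degree at most $q$. The VC dimension is therefore bounded in terms of $q$, whatever the field. \hfill$\blacklozenge$
\end{example}

\subsection{Limit theory for arbitrary summands}\label{sec:main}
The condition on the class is the following.

\begin{assumption}\label{ass:VC}
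The class $\A$ has VC dimension at most $d<\infty$, and $A+x\in\A$ whenever $A\in\A$ and $x\in G$.
\end{assumption}

Translation invariance gives
\begin{equation}\label{eq:contract}
\|\mu\omega\|\leqslant\|\mu\|\,|\omega|
\end{equation}
for finite signed measures $\mu$ and $\omega$. The VC dimension enters through a counting bound. The \textit{cells} of $A_1,\dots,A_N$ are the non-empty level sets of the map $x\mapsto(\mathbf 1_{A_1}(x),\dots,\mathbf 1_{A_N}(x))$. The dual class of $\A$ has VC dimension below $\kappa:=2^{d+1}$ (Assouad, 1983). By the lemma of Sauer (1972),
\begin{equation}\label{eq:cells}
\text{any $N$ sets in $\A$ have at most $(N+1)^\kappa$ cells.}
\end{equation}

The second assumption only excludes measurability pathologies.

\begin{assumption}\label{ass:meas}
For every $\varepsilon>0$ there is a finitely supported law $F_0$ with $\|F-F_0\|\leqslant\varepsilon$ and $\|\check F-\check F_0\|\leqslant\varepsilon$.
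\end{assumption}

It holds for every discrete $F$. It holds for \textit{every} $F$ if $G$ is Polish and $\A=\{A_\vartheta\}$ is a VC class indexed by a standard Borel space, with $\{(\vartheta,x):x\in A_\vartheta\}$ Borel. Indeed, empirical measures then converge uniformly on $\A\cup(-\A)$; see Vapnik and Chervonenkis (1971) and Dudley (1999). This covers Example \ref{ex:tame}.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:VC}--\ref{ass:meas} hold. For every $n\geqslant1$ there are $b\in G$ and a finitely supported measure $\nu\geqslant0$ such that
\[
\sup_{A\in\A}\big|F^n(A)-\big(\delta_b\,e(\nu)\big)(A)\big|\leqslant C(d)\,n^{-2/3}.
\]
The constant $C(d)$ does not depend on $G$, $\A$, $F$ or $n$.
\end{theorem}

\begin{remark}
The rate cannot be improved for any $d\geqslant1$. The half-lines $(-\infty,x]$ satisfy Assumption \ref{ass:VC} with $d=1$. Arak (1982) showed that for every $n$ there is a law $F$ on $\R$ such that $F^n$ is at distance at least $cn^{-2/3}$, on this class, from every infinitely divisible law.
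\end{remark}

\begin{remark}
Some restriction on $\A$ is needed, by the example of Zaitsev (1991). We do not claim that finite VC dimension is necessary. The approximating law may depend on $\A$, and the constant produced by the proof is large.
\end{remark}

\section{Construction of the approximating law}\label{sec:construction}

By Assumption \ref{ass:meas} it is enough to treat finitely supported laws, with bounds that do not depend on the size of the support. For such a law $F$, put
\begin{equation}\label{eq:H}
r=120,\qquad H=F^{\,r\lceil n^{3/4}\rceil},\qquad n_1=r^2\lceil n^{3/4}\rceil\lceil n^{1/12}\rceil .
\end{equation}
The law $H$ serves as a smoothing kernel, and $n_1=O(n^{5/6})$. The next result is the structure theorem.

\begin{proposition}\label{prop:reduce}
Under Assumption \ref{ass:VC} there are integers $K$ and $n_0$, depending only on $d$, such that the following holds for all $n\geqslant n_0$ and all finitely supported $F$.
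\begin{itemize}
\item[$(1)$] $\|(1-H\check H)^rF^{n_1}\|\leqslant Cn^{-4}$.
\item[$(2)$] There is a finitely supported law $F'$ that gives mass at least $1-n^{-2/3}$ to a set of at most $K$ points and satisfies $\|(F-F')H\|\leqslant Cn^{-2}$.
\end{itemize}
\end{proposition}

Part (2) replaces $F$ by $F'$ in the presence of smoothing, and part (1) will allow us to remove the smoothing. A law such as $F'$ can be treated in total variation.

\begin{proposition}\label{prop:atoms}
Let $K\geqslant1$, let $n$ be sufficiently large in terms of $K$, and put $\lambda=n/(2K)$. Suppose that the finitely supported law $W$ gives mass at least $1-n^{-2/3}$ to a set of at most $K$ points. Then there are $b,x_0\in G$ and a finitely supported measure $\nu\geqslant0$ such that
\[
\big|W^n-\delta_b\,e(\nu+\lambda W\delta_{-x_0})\big|\leqslant C(K)\,n^{-2/3}.
\]
\end{proposition}

The approximation in Theorem \ref{thm:main} is obtained as follows.

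\begin{algorithm}\label{algo}
Let $F$ be finitely supported and let $n$ be large.
\begin{enumerate}
\item Find $K$ and $F'$ from Proposition \ref{prop:reduce}.
\item Apply Proposition \ref{prop:atoms} to $W=F'$, and set $Q'=\delta_b\,e(\nu+\lambda F'\delta_{-x_0})$.
\item Return $Q=\delta_b\,e(\nu+\lambda F\delta_{-x_0})$.
\end{enumerate}
\end{algorithm}

\begin{remark}
The last step cannot be omitted, because $Q'$ may have large atoms when $F^n$ has none. Restoring $F$ inside the L\'evy measure makes $Q$ contain the factor $F^{n_1}$, apart from a part of small mass. Proposition \ref{prop:reduce}(1) then applies to $Q$ as well as to $F^n$.
\end{remark}

\section{Extensions}\label{sec:ext}

Section \ref{sec:stat} applies the theorem to nonlinear statistics. Section \ref{sec:sym} gives a faster rate for symmetrized laws.

\subsection{Statistics built from sample moments}\label{sec:stat}
Let $Y_1,\dots,Y_n$ be iid with values in any measurable space, and let $h$ be a measurable map from that space to $\R^q$.

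\begin{corollary}\label{cor:stat}
Let $\psi:\R^q\to\R$ be semialgebraic, or definable in an o-minimal expansion of the real field. Then there is an infinitely divisible random vector $Z$ such that
\[
\sup_{t\in\R}\Big|\PP\Big(\psi\Big(n^{-1}\sum_{i=1}^nh(Y_i)\Big)\leqslant t\Big)-\PP\big(\psi(Z)\leqslant t\big)\Big|\leqslant C(\psi)\,n^{-2/3}.
\]
The constant does not depend on $h$ or on the law of $Y_1$.
\end{corollary}

The corollary covers self-normalized sums, sample correlations, sample skewness and kurtosis, and heteroskedasticity-robust $t$-statistics with a fixed number of regressors. In each case we set $\psi=0$ where the usual formula is undefined. The observations may be discrete and may have arbitrarily heavy tails.

\subsection{Symmetrized laws}\label{sec:sym}
When the summands are differences of iid variables, the approximating law can be chosen independently of the class. It is then enough to restrict the translates of one set at a time.

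\begin{theorem}\label{thm:sym}
Suppose that the class of translates of a measurable set $A$ has VC dimension at most $d$, and that $F$ satisfies Assumption \ref{ass:meas} for this class. Then $P=F\check F$ satisfies, for all $n\geqslant1$,
\[
|P^n(A)-e(nP)(A)|+|P^n(A)-P^{n+1}(A)|\leqslant C(d)/n .
\]
\end{theorem}

For half-lines and for polyhedra, bounds of this order are due to Arak and Zaitsev and to G\"otze and Zaitsev, for all laws with a non-negative characteristic function; see Arak (1980) and G\"otze and Zaitsev (2021). Theorem \ref{thm:sym} includes the even powers of every symmetric law, with $P=F^2$. Symmetry of $P$ alone would not suffice, as is seen from $G=\Z$, $A=2\Z$ and $P=(\delta_1+\delta_{-1})/2$.

\section{Conclusion}
Kolmogorov's uniform limit theorem and its exact rate do not depend on the order structure of the line. Translation invariance and a polynomial bound on the number of cells are enough. Under these conditions the problem for an arbitrary law reduces to the problem for a multinomial law with boundedly many categories. The exponent $2/3$ comes from that finite problem. It balances the cost of making the rare summands Poisson against the cost of rounding a shift to an element of the group.

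\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
\textsc{Alon, N., J. Fox, and Y. Zhao} (2019): ``Efficient arithmetic regularity and removal lemmas for induced bipartite patterns,'' \emph{Discrete Analysis}; arXiv:1801.04675.

\textsc{Arak, T. V.} (1980): ``On the approximation by the accompanying laws of $n$-fold convolutions of distributions with nonnegative characteristic functions,'' \emph{Theory of Probability and Its Applications}, 25.

\textsc{Arak, T. V.} (1981): ``On the rate of convergence in Kolmogorov's uniform limit theorem. I, II,'' \emph{Theory of Probability and Its Applications}, 26.

\textsc{Arak, T. V.} (1982): ``An improvement of the lower bound for the rate of convergence in Kolmogorov's uniform limit theorem,'' \emph{Theory of Probability and Its Applications}, 27.

\textsc{Arak, T. V. and A. Yu. Zaitsev} (1988): \emph{Uniform Limit Theorems for Sums of Independent Random Variables}, Proceedings of the Steklov Institute of Mathematics, 174.

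\textsc{Assouad, P.} (1983): ``Densit\'e et dimension,'' \emph{Annales de l'Institut Fourier}, 33.

\textsc{Barbour, A. D. and P. Hall} (1984): ``On the rate of Poisson convergence,'' \emph{Mathematical Proceedings of the Cambridge Philosophical Society}, 95.

\textsc{Boucheron, S., G. Lugosi, and P. Massart} (2013): \emph{Concentration Inequalities}, Oxford University Press.

\textsc{Conant, G., A. Pillay, and C. Terry} (2022): ``Structure and regularity for subsets of groups with finite VC-dimension,'' \emph{Journal of the European Mathematical Society}, 24.

\textsc{Croot, E. and O. Sisask} (2010): ``A probabilistic technique for finding almost-periods of convolutions,'' \emph{Geometric and Functional Analysis}, 20.

\textsc{van den Dries, L.} (1998): \emph{Tame Topology and O-minimal Structures}, Cambridge University Press.

\textsc{Dudley, R. M.} (1999): \emph{Uniform Central Limit Theorems}, Cambridge University Press.

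\textsc{G\"otze, F. and A. Yu. Zaitsev} (2021): ``Convergence to infinite-dimensional compound Poisson distributions on convex polyhedra,'' arXiv:2109.11845.

\textsc{Kolmogorov, A. N.} (1956): ``Two uniform limit theorems for sums of independent random variables,'' \emph{Theory of Probability and Its Applications}, 1.

\textsc{Kolmogorov, A. N.} (1963): ``Approximation of distributions of sums of independent terms by infinitely divisible distributions,'' \emph{Trudy Moskovskogo Matematicheskogo Obshchestva}, 12.

\textsc{Marchaud, A.} (1927): ``Sur les d\'eriv\'ees et sur les diff\'erences des fonctions de variables r\'eelles,'' \emph{Journal de Math\'ematiques Pures et Appliqu\'ees}, 6.

\textsc{Pisier, G.} (1981): ``Remarques sur un r\'esultat non publi\'e de B. Maurey,'' \emph{S\'eminaire d'Analyse Fonctionnelle 1980--1981}, \'Ecole Polytechnique.

\textsc{Presman, \`E. L.} (1973): ``On a multidimensional version of the Kolmogorov uniform theorem,'' \emph{Theory of Probability and Its Applications}, 18.

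\textsc{Presman, \`E. L.} (1983): ``Approximation of binomial distributions by infinitely divisible ones,'' \emph{Theory of Probability and Its Applications}, 28.

\textsc{Prokhorov, Yu. V.} (1960): ``On a uniform limit theorem of A. N. Kolmogorov,'' \emph{Theory of Probability and Its Applications}, 5.

\textsc{Sauer, N.} (1972): ``On the density of families of sets,'' \emph{Journal of Combinatorial Theory, Series A}, 13.

\textsc{Sisask, O.} (2021): ``Convolutions of sets with bounded VC-dimension are uniformly continuous,'' \emph{Discrete Analysis}; arXiv:1802.02836.

\textsc{Tao, T. and V. Vu} (2009): ``Inverse Littlewood--Offord theorems and the condition number of random discrete matrices,'' \emph{Annals of Mathematics}, 169.

\textsc{Vapnik, V. N. and A. Ya. Chervonenkis} (1971): ``On the uniform convergence of relative frequencies of events to their probabilities,'' \emph{Theory of Probability and Its Applications}, 16.

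\textsc{Zaitsev, A. Yu.} (1991): ``An example of a distribution whose set of $n$-fold convolutions is uniformly separated from the set of infinitely divisible laws in distance in variation,'' \emph{Theory of Probability and Its Applications}, 36.
\par\endgroup

\appendix

\section{Proofs of Theorem \ref{thm:main} and Proposition \ref{prop:reduce}}

\subsection{Proof of Theorem \ref{thm:main}}
Since $C(d)$ may be enlarged, we can take $n$ large in terms of $d$. By telescoping and \eqref{eq:contract}, $\|F^n-F_0^n\|\leqslant n\|F-F_0\|$. Assumption \ref{ass:meas} with $\varepsilon=n^{-2}$ therefore lets us assume that $F$ is finitely supported.

Let $F'$, $Q'$ and $Q$ be given by Algorithm \ref{algo}. If $\Lambda$ is Poisson with mean $\lambda=n/(2K)$, then
\begin{equation}\label{eq:Qmix}
Q=\delta_b\,e(\nu)\,\E\big[\delta_{-\Lambda x_0}F^{\Lambda}\big],
\end{equation}
and the same formula with $F'$ in place of $F$ gives $Q'$. Telescoping and Proposition \ref{prop:reduce}(2) show that $\|(F^j-F'^{\,j})H\|\leqslant Cjn^{-2}$ for all $j\geqslant0$. With $\mu=F^n-Q$, Proposition \ref{prop:atoms} then gives
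\begin{equation}\label{eq:smoothed}
\|\mu H\|\leqslant\|(F^n-F'^{\,n})H\|+|F'^{\,n}-Q'|+\|(Q'-Q)H\|\leqslant Cn^{-2/3}.
\end{equation}

It remains to remove $H$. By the binomial formula, $1-(1-H\check H)^r=H\omega$ with $|\omega|\leqslant2^r$. Hence
\begin{equation}\label{eq:unsmooth}
\|\mu\|\leqslant2^r\|\mu H\|+\|(1-H\check H)^r\mu\|.
\end{equation}
By Proposition \ref{prop:reduce}(1) and \eqref{eq:contract}, $\|(1-H\check H)^rF^j\|\leqslant Cn^{-4}$ for every $j\geqslant n_1$. For large $n$ we have $n_1\leqslant\lambda/2$, so Chebyshev's inequality gives $\PP(\Lambda<n_1)\leqslant C/n$. In view of \eqref{eq:Qmix}, the last term of \eqref{eq:unsmooth} is at most $Cn^{-4}+2^r\PP(\Lambda<n_1)\leqslant C/n$. Together with \eqref{eq:smoothed}, this yields $\|\mu\|\leqslant Cn^{-2/3}$. \hfill$\square$

\subsection{Proof of Proposition \ref{prop:reduce}}
All measures in this subsection are finitely supported. For $N\geqslant1$, let $\|\mu\|_N$ be the supremum of $\mu(f)$ over the functions $f:G\to[-1,1]$ that are constant on the cells of some $N$ sets in $\A$, with repetitions allowed. The supremum is attained, because $\A$ has finitely many traces on the support of $\mu$. Each $\|\cdot\|_N$ is a translation-invariant seminorm, these seminorms increase with $N$, and
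\[
\|\mu\|\leqslant\|\mu\|_N\leqslant|\mu|.
\]
We use Lemmas \ref{lem:influence} and \ref{lem:product}, which are proved at the end of the subsection. Put $J=n^8$ and $N=J^r$, and let $n$ be large in terms of $d$.

\medskip\noindent\textit{Proof of (1).}
Let $m'=\lceil n^{1/12}\rceil$, and let $Z$ and $Z'$ be independent with law $H$. Then $1-H\check H=\E[(\delta_{Z'}-\delta_Z)\delta_{-Z'}]$. By Lemma \ref{lem:influence},
\[
\|(1-H\check H)H^{m'}\|_N\leqslant\E\|(\delta_{Z'}-\delta_Z)H^{m'}\|_N\leqslant Cn^{-1/24}\sqrt{\log n}\leqslant n^{-1/30}.
\]
Apply Lemma \ref{lem:product} to $r$ copies of this measure. Since $r/30=4$ and $H^{rm'}=F^{n_1}$, we obtain (1).

\medskip\noindent\textit{Proof of (2).} We proceed in five steps.

\smallskip\noindent\textit{Step 1: Most summands are small.}
Let $m=\lceil n^{3/4}\rceil$ and $\eta(x)=\|\Delta_xF^m\|_N$, and let $X$ have law $F$. By Lemma \ref{lem:influence}, some $a\in G$ satisfies $\E\,\eta(X-a)^2\leqslant Cn^{-3/4}\log n$. Translating $F$ changes neither $\eta$ nor the assertion, so we may assume $a=0$. Let $B$ be the set of points $x$ in the support of $F$ with $\eta(x)\leqslant n^{-1/30}$. Markov's inequality gives
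\begin{equation}\label{eq:B}
p:=1-F(B)\leqslant Cn^{-41/60}\log n\leqslant n^{-2/3}.
\end{equation}
Since $H=(F^m)^r$, Lemma \ref{lem:product} gives
\begin{equation}\label{eq:nil}
\|\Delta_{u_1}\cdots\Delta_{u_r}H\|\leqslant Cn^{-4}\qquad\text{for all }u_1,\dots,u_r\in B,
\end{equation}
where the $u_i$ need not be distinct.

\smallskip\noindent\textit{Step 2: A Taylor formula.}
Let $k=9r\kappa$ and $L=\lfloor n^{1/r}\rfloor$. Take $u=(u_1,\dots,u_j)\in B^j$ with $j\leqslant k$. For a multi-index $\alpha$, write $\Delta_u^\alpha=\prod_i\Delta_{u_i}^{\alpha_i}$ and $|\alpha|=\sum_i\alpha_i$. For $v\in\R^j$ define
\[
T_u(v)=\sum_{|\alpha|<r}\binom v\alpha\Delta_u^\alpha,\qquad\binom v\alpha=\prod_i\binom{v_i}{\alpha_i}.
\]
This is a measure-valued polynomial in $v$ of total degree less than $r$. For $v\in\Z^j$, write $v\cdot u=\sum_iv_iu_i$. We claim that
\begin{equation}\label{eq:taylor}
\|(\delta_{v\cdot u}-T_u(v))H\|\leqslant Cn^{-3}\qquad\text{for }v\in\Z^j\text{ with }\max_i|v_i|\leqslant rL.
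\end{equation}
Let $e_i$ be the $i$th unit vector. Pascal's rule gives
\[
\delta_{u_i}T_u(v)=T_u(v+e_i)+\sum_{|\alpha|=r-1}\binom v\alpha\Delta_u^{\alpha+e_i}.
\]
By translation invariance and \eqref{eq:nil}, the left-hand sides of \eqref{eq:taylor} at $v$ and at $v+e_i$ therefore differ by at most $CL^{r-1}n^{-4}$. The left-hand side vanishes at $v=0$, and every $v$ in the box is reached from $0$ by at most $krL$ unit steps inside the box. As $L^r\leqslant n$, \eqref{eq:taylor} follows.

\smallskip\noindent\textit{Step 3: Any $k$ small points satisfy a relation.}
Call $u\in B^j$ \textit{dependent} if there is a non-zero $q\in\Z^j$ with $\max_i|q_i|\leqslant L$ and $\|\Delta_{q\cdot u}H\|\leqslant n^{-2}$. We show that every $u\in B^k$ is dependent.

Let $s$ be the number of multi-indices in $k$ variables with $|\alpha|<r$; it depends only on $d$. Each $A\in\A$ defines a vector $((\Delta_u^\alpha H)(A))_{|\alpha|<r}\in\R^s$, and only finitely many vectors arise in this way. Choose $A_1,\dots,A_{s'}$, with $s'\leqslant s$, whose vectors form a basis of maximal volume for their common span. By Cramer's rule, every other vector has coordinates in $[-1,1]$ in this basis. Thus
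\begin{equation}\label{eq:witness}
\|\mu\|\leqslant\sum_{i\leqslant s'}|\mu(A_i)|\qquad\text{for }\mu\in\operatorname{span}\{\Delta_u^\alpha H:|\alpha|<r\}.
\end{equation}

Draw $y_1,\dots,y_J$ independently from $H$. For given $i$ and $v\in\{0,\dots,L\}^k$, Hoeffding's inequality shows that
\begin{equation}\label{eq:sample}
\Big|(\delta_{v\cdot u}H)(A_i)-J^{-1}\sum_{l\leqslant J}\mathbf 1\{v\cdot u\in A_i-y_l\}\Big|\leqslant n^{-3}
\end{equation}
fails with probability at most $2\exp(-2n^2)$. The number of pairs $(i,v)$ is at most $n^C$, so we can fix a sample for which \eqref{eq:sample} holds for all of them.

By \eqref{eq:cells}, the sets $A_i-y_l$ have at most $(sJ+1)^\kappa\leqslant Cn^{8\kappa}$ cells. The number of vectors $v$ is $(L+1)^k\geqslant n^{9\kappa}$. Hence there are $v\neq v'$ for which $v\cdot u$ and $v'\cdot u$ lie in the same cell. For these two vectors the sample averages in \eqref{eq:sample} coincide. By \eqref{eq:sample} and \eqref{eq:taylor}, the measure $(T_u(v)-T_u(v'))H$ has absolute value at most $Cn^{-3}$ on each $A_i$. Now \eqref{eq:witness} and a second use of \eqref{eq:taylor} give
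\[
\|(\delta_{v\cdot u}-\delta_{v'\cdot u})H\|\leqslant Cn^{-3}\leqslant n^{-2}.
\]
So $u$ is dependent, with $q=v-v'$.

\smallskip\noindent\textit{Step 4: Finite rank.}
The empty tuple is not dependent, and any extension of a dependent tuple is dependent. Let $u\in B^j$ be a tuple of maximal length that is not dependent. By Step 3, $j<k$.

Fix $x\in B$. The tuple $u'=(x,u_1,\dots,u_j)$ is dependent, with a vector $q=(q_0,\dots,q_j)$. We have $q_0\neq0$, since $u$ is not dependent. Let $e_0$ be the unit vector of the coordinate of $x$, and consider
\[
\Pi(t)=\big(T_{u'}(e_0+tq)-\delta_x\big)H,\qquad t\in\R.
\]
This is a polynomial in $t$ of degree less than $r$. For $t=0,1,\dots,r-1$, \eqref{eq:taylor} applies at $e_0+tq$, and so
\[
\|\Pi(t)\|\leqslant Cn^{-3}+\|\Delta_{tq\cdot u'}H\|\leqslant Cn^{-3}+t\,\|\Delta_{q\cdot u'}H\|\leqslant Cn^{-2}.
\]
By Lagrange interpolation, $\|\Pi(t)\|\leqslant Cn^{-2}$ for all real $t\in[-1,1]$. Take $t=-1/q_0$. The $x$-coordinate of $e_0+tq$ is then zero, so all terms of $T_{u'}(e_0+tq)$ that involve this coordinate vanish. We have found a measure $\pi_x$ such that
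\begin{equation}\label{eq:rank}
\|(\delta_x-\pi_x)H\|\leqslant Cn^{-2},\qquad\pi_x\in\operatorname{span}\{\Delta_u^\alpha:|\alpha|<r\}.
\end{equation}
This span has dimension at most $s$ and does not depend on $x$.

\smallskip\noindent\textit{Step 5: Quadrature.}
Write $F=(1-p)U+pV$, where $U$ is $F$ conditioned on $B$ and $V$ is a law. By Carath\'eodory's theorem, there is a law $U'$ on at most $K=s+1$ points of $B$ with $\int\pi_x\,U'(dx)=\int\pi_x\,U(dx)$. Integrating \eqref{eq:rank} against $U$ and against $U'$ gives $\|(U-U')H\|\leqslant Cn^{-2}$. By \eqref{eq:B}, the law $F'=(1-p)U'+pV$ has the properties in (2). \hfill$\square$

\begin{lemma}\label{lem:influence}
Let $X$ and $X'$ be independent with a finitely supported law $W$. Under Assumption \ref{ass:VC}, for all integers $m,N\geqslant1$,
\[
\E\,\|(\delta_X-\delta_{X'})W^m\|_N^2\leqslant\frac{8\kappa\log(mN+1)}{m}.
\]
\end{lemma}
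\textbf{Proof of Lemma \ref{lem:influence}:}
Convolution with a law does not increase $\|\cdot\|_N$. It therefore suffices to bound $\E\,\zeta(X,X')^2$, where $\zeta(x,x')=\|(\delta_x-\delta_{x'})W^{m-1}\|_N$. For each pair $(x,x')$, fix a function $f_{x,x'}$ that attains this supremum.

Let $X_i^+$ and $X_i^-$, $i\leqslant m$, be independent with law $W$, and let $\varepsilon_1,\dots,\varepsilon_m$ be independent uniform signs, independent of these variables. Put
\[
S=\sum_{i\leqslant m}X_i^{\varepsilon_i},\qquad f_i=f_{X_i^+,X_i^-},\qquad\zeta_i=\zeta(X_i^+,X_i^-).
\]
Given $(X_i^+,X_i^-,\varepsilon_i)$, the sum of the other $m-1$ terms of $S$ has law $W^{m-1}$. Hence $\E[\varepsilon_if_i(S)\mid X_i^+,X_i^-]=\zeta_i/2$, and
\begin{equation}\label{eq:corr}
\frac m2\,\E\zeta_1^2=\E\sum_i\varepsilon_i\zeta_if_i(S)\leqslant\E\max_{z\in G}\sum_i\varepsilon_i\zeta_if_i(z).
\end{equation}

Now condition on all the pairs. The functions $f_1,\dots,f_m$ are constant on the cells of $mN$ sets in $\A$. As $z$ ranges over $G$, the vector $(\zeta_if_i(z))_{i\leqslant m}$ therefore takes at most $(mN+1)^\kappa$ values, each of squared length at most $\sum_i\zeta_i^2$. For $M$ vectors $a$ of length at most $R$, one has $\E\max_a\sum_i\varepsilon_ia_i\leqslant R\sqrt{2\log M}$ (Boucheron, Lugosi and Massart, 2013, Section 2.5). With Jensen's inequality, the right-hand side of \eqref{eq:corr} is thus at most $(2\kappa\log(mN+1)\,m\,\E\zeta_1^2)^{1/2}$. Solving for $\E\zeta_1^2$ proves the lemma. \hfill$\square$

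\begin{lemma}\label{lem:product}
Let $\A$ be translation invariant. For finitely supported signed measures $\mu_1,\dots,\mu_r$ and all integers $r,J\geqslant1$,
\[
\|\mu_1\cdots\mu_r\|\leqslant\prod_{i\leqslant r}\|\mu_i\|_{J^r}+rJ^{-1/2}\prod_{i\leqslant r}|\mu_i|.
\]
\end{lemma}
\textbf{Proof of Lemma \ref{lem:product}:}
We first show that, for finitely supported $\mu$ and $\omega$ and all $N\geqslant1$,
\begin{equation}\label{eq:two}
\|\mu\omega\|_N\leqslant\|\omega\|_N\|\mu\|_{NJ}+J^{-1/2}|\mu||\omega|.
\end{equation}
We may assume $\omega\neq0$. Let $f:G\to[-1,1]$ be constant on the cells of $A_1,\dots,A_N$, and put $g(x)=\int f(x+y)\,\omega(dy)$. Then $(\mu\omega)(f)=\mu(g)$. By translation invariance, $|g(x)|\leqslant\|\omega\|_N$ for all $x$.

Draw $y_1,\dots,y_J$ independently, with probabilities $|\omega(\{y\})|/|\omega|$, and set
\[
\hat g(x)=\frac{|\omega|}{J}\sum_{l\leqslant J}\operatorname{sign}\big(\omega(\{y_l\})\big)\,f(x+y_l).
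\]
For each $x$, this has mean $g(x)$ and variance at most $|\omega|^2/J$. Let $\tilde g$ be $\hat g$ truncated at $\pm\|\omega\|_N$. Truncation does not increase the distance to $g$, so $\E|\tilde g(x)-g(x)|\leqslant|\omega|J^{-1/2}$. Moreover, $\tilde g$ is constant on the cells of the $NJ$ sets $A_i-y_l$, so $\mu(\tilde g)\leqslant\|\omega\|_N\|\mu\|_{NJ}$. Writing $\mu(g)=\E\mu(\tilde g)+\E\mu(g-\tilde g)$ gives \eqref{eq:two}.

Start from $\|\mu_1\cdots\mu_r\|\leqslant\|\mu_1\cdots\mu_r\|_1$ and remove one factor at a time by \eqref{eq:two}, with $N=1,J,\dots,J^{r-2}$. Using $\|\mu_i\|_N\leqslant|\mu_i|$ in the error terms gives the lemma. \hfill$\square$

\section{Proof of Proposition \ref{prop:atoms}}
In this appendix, constants depend only on $K$. Among the given points, keep those whose $W$-mass is at least $n^{-2/3}$, and let $U$ be $W$ conditioned on them. Then
\[
W=(1-p)U+pV,\qquad p\leqslant(K+1)n^{-2/3},\qquad U=\sum_{j=0}^kp_j\delta_{x_j},
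\]
where $V$ is a finitely supported law, $k<K$, and $p_0\geqslant\dots\geqslant p_k\geqslant n^{-2/3}$. In particular, $p_0\geqslant1/K$. Replacing $W$ by $W\delta_{-x_0}$ only changes $b$, so we assume $x_0=0$.

We first separate the rare part $V$. Let $S$ be a sum of $\ell$ independent draws from $U$, and let $M_j$ count the draws equal to $x_j$. By exchangeability, $\delta_{x_j}U^{\ell-1}=\E[M_j(\ell p_j)^{-1}\delta_S]$. Hence
\[
|(\delta_{x_j}-U)U^{\ell-1}|\leqslant\E\,|M_j/(\ell p_j)-1|\leqslant(\ell p_j)^{-1/2}.
\]
Since $1-U\check U=-\frac12\sum_{i,j}p_ip_j(\delta_{x_i}-\delta_{x_j})^2\delta_{-x_i-x_j}$, it follows that
\begin{equation}\label{eq:UU}
|(1-U\check U)U^{2\ell-2}|\leqslant\sum_{i,j}p_ip_j\Big(\frac1{\ell p_i}+\frac1{\ell p_j}\Big)\leqslant\frac{2K}{\ell}.
\end{equation}

Let $M$ be binomial with parameters $(n,p)$. Then
\[
W^n-U^n(1-p+pV\check U)^n=\E\big[V^MU^{n-M}\big(1-(U\check U)^M\big)\big].
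\]
When $M\leqslant n/2$, the measure in brackets has norm at most $CM/n$, by telescoping and \eqref{eq:UU} with $\ell=\lceil n/4\rceil$. Also $\PP(M>n/2)\leqslant2p$. So the difference above has norm at most $Cp$. The binomial law and the Poisson law with mean $np$ differ by at most $2p$ in norm (Barbour and Hall, 1984). Therefore
\[
|W^n-U^ne(npV\check U)|\leqslant Cp\leqslant Cn^{-2/3}.
\]

Next, apply Lemma \ref{lem:multi} below and map $\Z^k$ to $G$ by the homomorphism $e_j\mapsto x_j$. This gives $b\in G$ and a finitely supported $\nu_0\geqslant\lambda\sum_{j\geqslant1}p_j\delta_{x_j}$ with $|U^n-\delta_be(\nu_0)|\leqslant Cn^{-2/3}$. If $k=0$, we take $b=0$ and $\nu_0=0$. With $\nu_1=\nu_0+npV\check U+n\delta_0$, we obtain
\[
|W^n-\delta_be(\nu_1)|\leqslant Cn^{-2/3}.
\]
Finally, $V\check U\geqslant p_0V\geqslant V/K$, so $\nu_1\geqslant\lambda W$. The proposition follows with $\nu=\nu_1-\lambda W$. \hfill$\square$

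\begin{lemma}\label{lem:multi}
Let $1\leqslant k<K$, and let $U=p_0\delta_0+\sum_{j=1}^kp_j\delta_{e_j}$ be a law on $\Z^k$ with $p_0\geqslant\dots\geqslant p_k\geqslant n^{-2/3}$. If $n$ is large in terms of $K$, there are $\beta\in\Z^k$ and a finitely supported measure $\nu\geqslant0$ on $\Z^k$ such that $\nu(\{e_j\})\geqslant np_j/(2K)$ for $1\leqslant j\leqslant k$ and
\[
|U^n-\delta_\beta\,e(\nu)|\leqslant C(K)\,n^{-2/3}.
\]
\end{lemma}
\textbf{Proof of Lemma \ref{lem:multi}:}
Put $\sigma_j=\sqrt{np_j}\geqslant n^{1/6}$. We consider $\theta=\tau+\mathrm it\in\mathbb C^k$ with $|\tau_j|\leqslant1/\sigma_j$ and $|t_j|\leqslant\pi$. Set $\theta_0=0$ and
\[
s=1+\max_j\sigma_j|t_j|,\qquad a_l=\sum_jp_j\theta_j^l,\qquad g(\theta)=\sum_{j=0}^kp_j\mathrm e^{\theta_j},\qquad\varphi(z)=\mathrm e^z-1-z.
\]
Then $g^n$ is the moment generating function of $U^n$. We have $|\theta_j|\leqslant\min(5,s/\sigma_j)$, and hence
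\begin{equation}\label{eq:sizes}
p_j|\theta_j|\leqslant s\sqrt{p_j/n},\qquad p_j|\theta_j|^2\leqslant s^2/n,\qquad p_j|\theta_j|^3\leqslant s^3n^{-7/6}.
\end{equation}
In particular, $y=g(\theta)-1$ satisfies $|y|\leqslant Csn^{-1/2}$. Fix $c_0>0$ such that $|y|\leqslant1/2$ when $s\leqslant c_0\sqrt n$. Call a function \textit{negligible} if it is bounded by $Cs^6n^{-2/3}$ in this region, and write $\approx$ for equality up to a negligible function.

In Steps 1--3 we construct $\nu$ such that
\begin{equation}\label{eq:Psi}
\Psi(\theta):=na_1+\sum_w\nu(\{w\})\,\varphi(\langle w,\theta\rangle)\approx n\log g(\theta)
\end{equation}
and such that $\beta:=n(p_1,\dots,p_k)-\sum_w\nu(\{w\})\,w$ lies in $\Z^k$. The function $\mathrm e^\Psi$ is then the moment generating function of $\delta_\beta e(\nu)$.

\smallskip\noindent\textit{Step 1: All terms except the cubic ones.}
By \eqref{eq:sizes}, $y=a_1+a_2/2+O(s^3n^{-7/6})$. Expanding $\log(1+y)$ to third order gives
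\begin{equation}\label{eq:log}
n\log g\approx na_1+n\sum_jp_j\varphi(\theta_j)-\frac n2(a_1^2+a_1a_2)+\frac n3a_1^3.
\end{equation}
Our first approximation is
\[
\Psi_0=na_1+n\sum_{0\leqslant i<j\leqslant k}p_ip_j\,\varphi(\theta_j-\theta_i).
\]
Let $\rho(z)=\varphi(z)-z^2/2-z^3/6$. Then $|\rho(\theta_j-\theta_i)-\rho(\theta_j)|\leqslant C|\theta_i|(|\theta_i|+|\theta_j|)^3$. For $i<j$, the products $np_ip_j|\theta_i|^l|\theta_j|^{4-l}$ with $l=1,2,3,4$ are negligible by \eqref{eq:sizes}; for $l=4$ we use $p_j\leqslant p_i$. Furthermore, $\sum_{i<j}p_i=1-O(p_j)$, and $np_j^2|\theta_j|^4$ is negligible. Consequently,
\[
n\sum_{i<j}p_ip_j\,\rho(\theta_j-\theta_i)\approx n\sum_jp_j\rho(\theta_j).
\]
The quadratic terms of $\Psi_0$ and of \eqref{eq:log} both equal $n(a_2-a_1^2)/2$. Subtracting the cubic terms, we find
\begin{equation}\label{eq:cubic}
n\log g-\Psi_0\approx\frac n3\Big[a_1^3+\sum_{1\leqslant i<j}p_ip_j(\theta_i^3-3\theta_i^2\theta_j)-\sum_{j\geqslant1}p_j^2\theta_j^3\Big].
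\end{equation}

\smallskip\noindent\textit{Step 2: The cubic terms.}
After $a_1^3$ is expanded, the right-hand side of \eqref{eq:cubic} is a sum of at most $C$ terms $\gamma\,\theta_{j_1}\theta_{j_2}\theta_{j_3}$, in which indices may repeat. For such a term, let $p_*$ be the smallest of the probabilities that appear as factors of $\gamma$. Inspection of each type of term, with \eqref{eq:sizes}, gives
\[
|\gamma|\leqslant np_*,\qquad p_*\leqslant\min_lp_{j_l},\qquad|\gamma\,\theta_{j_1}\theta_{j_2}\theta_{j_3}|\leqslant s^3\sqrt{p_*/n}.
\]
Terms with $p_*<n^{-1/3}$ are therefore negligible, and we drop them.

For each remaining term, we add to $\Psi_0$ the function
\begin{equation}\label{eq:gadget}
\frac{|\gamma|}{4R^3}\sum_{\varepsilon}\varphi\Big(R\sum_{l=1}^3\varepsilon_l\theta_{j_l}\Big)+\frac{|\gamma|}{R}\sum_{l=1}^3\Big(\frac14\varphi(2\theta_{j_l})-2\varphi(\theta_{j_l})\Big).
\end{equation}
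Here $R=R(K)$ is a positive integer, and $\varepsilon$ runs over the four sign vectors with $\varepsilon_1\varepsilon_2\varepsilon_3=\operatorname{sign}\gamma$. Over these four vectors, each $\varepsilon_l$ sums to zero, and so does each $\varepsilon_l\varepsilon_{l'}$ with $l\neq l'$. It follows that \eqref{eq:gadget} has quadratic part zero and cubic part $\gamma\,\theta_{j_1}\theta_{j_2}\theta_{j_3}$. Its remainder is at most
\[
C|\gamma|\sum_l|\theta_{j_l}|^4\leqslant\frac{Cs^4}{np_*}\leqslant Cs^4n^{-2/3}.
\]

The only negative weights in \eqref{eq:gadget} are at the unit vectors. Their total at $e_j$ is at most $C'np_j/R$, where $C'$ depends on $K$ but not on $R$. We choose $R$ so that this is at most $np_j/(4K)$.

\smallskip\noindent\textit{Step 3: Rounding the shift.}
The function
\[
\tfrac13\varphi(-\theta_j)+\tfrac16\varphi(2\theta_j)-\varphi(\theta_j)
\]
has no Taylor terms of degree below four. It is negligible, because $|\theta_j|^4\leqslant s^4\sigma_j^{-4}\leqslant s^4n^{-2/3}$. Adding $c_j$ times this function increases $\beta_j$ by $c_j$ and leaves the other coordinates of $\beta$ unchanged. We choose $c_j\in[0,1)$ so that $\beta\in\Z^k$.

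This defines $\nu$, and \eqref{eq:Psi} holds. The weight of $e_j$ in $\Psi_0$ is $np_0p_j\geqslant np_j/K$. For large $n$ we therefore have
\[
\nu(\{e_j\})\geqslant\frac{np_j}{K}-\frac{np_j}{4K}-1\geqslant\frac{np_j}{2K}.
\]
All other weights are non-negative. By construction, the support of $\nu$ lies in a ball of radius $C$, and $\nu(\{w:w_j\neq0\})\leqslant Cnp_j$ for each $j$.

\smallskip\noindent\textit{Step 4: Inversion.}
Write $\Sigma(t)=\sum_j\sigma_j^2t_j^2$. The properties of $\nu$ just listed give
\[
\operatorname{Re}(\Psi-na_1)=\sum_w\nu(\{w\})\big[\varphi(\langle w,\tau\rangle)-\mathrm e^{\langle w,\tau\rangle}(1-\cos\langle w,t\rangle)\big]\leqslant C-c\,\Sigma(t).
\]
For $g$, keeping only the pairs with $i=0$ in the sum below, we have
\[
|g(\theta)|^2=g(\tau)^2-2\sum_{i<j}p_ip_j\mathrm e^{\tau_i+\tau_j}\big(1-\cos(t_i-t_j)\big)\leqslant g(\tau)^2\big(1-c\,\Sigma(t)/n\big).
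\]
Also, $n\log g(\tau)\leqslant n\sum_jp_j(\mathrm e^{\tau_j}-1)\leqslant n\operatorname{Re}a_1+C$. Thus both $|\mathrm e^{-na_1}g^n|$ and $|\mathrm e^{\Psi-na_1}|$ are at most $C\mathrm e^{-c\Sigma(t)}$. With a smaller $c$, it follows that
\begin{equation}\label{eq:fourier}
\big|\mathrm e^{-na_1}\big(g(\theta)^n-\mathrm e^{\Psi(\theta)}\big)\big|\leqslant Cn^{-2/3}\mathrm e^{-c\Sigma(t)}.
\end{equation}
Indeed, for $s\leqslant c_0\sqrt n$ we use \eqref{eq:Psi} and the inequality $|\mathrm e^z-\mathrm e^{z'}|\leqslant|z-z'|\max(|\mathrm e^z|,|\mathrm e^{z'}|)$, and absorb the factor $s^6$ in the exponential. For $s>c_0\sqrt n$ we have $\Sigma(t)\geqslant cn$, and we bound the two terms separately.

Let $\mu=U^n-\delta_\beta e(\nu)$ and $z\in\Z^k$. For any $\tau$,
\[
\mu(\{z\})=(2\pi)^{-k}\int_{[-\pi,\pi]^k}\big(g(\theta)^n-\mathrm e^{\Psi(\theta)}\big)\,\mathrm e^{-\langle z,\theta\rangle}\,dt.
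\]
Take $\tau_j=\operatorname{sign}(z_j-np_j)/\sigma_j$. Then \eqref{eq:fourier} gives
\[
|\mu(\{z\})|\leqslant Cn^{-2/3}\prod_{j=1}^k\sigma_j^{-1}\exp\big(-|z_j-np_j|/\sigma_j\big).
\]
Summing over $z$ proves the lemma. \hfill$\square$

\section{Proofs for Section \ref{sec:ext}}

\subsection{Proof of Corollary \ref{cor:stat}}
The sets $\{x:\psi(x+y)\leqslant t\}$, with $(y,t)\in\R^{q+1}$, form a translation-invariant definable family. By Example \ref{ex:tame}, its VC dimension is finite, and this dimension depends only on $\psi$. Definable sets are Borel, so Assumption \ref{ass:meas} holds for every law. Apply Theorem \ref{thm:main} to the law of $h(Y_1)/n$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:sym}}
Let $\A$ be the class of translates of $A$. If $F_0$ is as in Assumption \ref{ass:meas}, then $\|F\check F-F_0\check F_0\|\leqslant2\varepsilon$. By telescoping, replacing $F$ by $F_0$ changes the left-hand side of the theorem by at most $Cn\varepsilon$. We may therefore assume that $F$ is finitely supported.

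For $j,k\geqslant1$, put $a_j(k)=\|(1-P^k)^jP^n\|$, so that $a_j(k)\leqslant2^j$. Suppose that $m=\lfloor n/(6k)\rfloor\geqslant1$. As in the proof of Proposition \ref{prop:reduce}(1), Lemma \ref{lem:influence} with $W=F^k$ gives
\[
\|(1-P^k)F^{km}\|_N\leqslant\big(8\kappa\log(mN+1)/m\big)^{1/2}\qquad\text{for all }N.
\]
Apply Lemma \ref{lem:product} with six factors and $J=m^5$. Since $P^n$ contains the factor $F^{6km}$, we obtain $a_6(k)\leqslant Cm^{-5/2}$. Hence, for all $k\geqslant1$,
\begin{equation}\label{eq:a6}
a_6(k)\leqslant C\min\{1,(k/n)^{5/2}\}.
\end{equation}

We lower the order of the difference by the argument of Marchaud (1927). For any law $Y$,
\[
(1-Y)^j=2^{-j}(1-Y^2)^j+\tfrac12(1-Y)^{j+1}\sum_{i=0}^{j-1}\Big(\frac{1+Y}2\Big)^i .
\]
With $Y=P^k$, this gives $a_j(k)\leqslant2^{-j}a_j(2k)+(j/2)\,a_{j+1}(k)$. Since $a_j$ is bounded, iteration yields
\[
a_j(k)\leqslant\frac j2\sum_{i\geqslant0}2^{-ij}a_{j+1}(2^ik).
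\]
Taking $j=5,4,3$ shows that $a_5$, $a_4$ and $a_3$ also satisfy the bound \eqref{eq:a6}. Taking $j=2$ gives $a_2(k)\leqslant C\min\{1,(k/n)^2\}$, and then $j=1$ gives $a_1(k)\leqslant Ck/n$. With $k=1$, we conclude that for all $n\geqslant1$,
\begin{equation}\label{eq:diff}
\|(1-P)P^n\|\leqslant C/n,\qquad\|(1-P)^2P^n\|\leqslant C/n^2.
\end{equation}

The first inequality bounds $|P^n(A)-P^{n+1}(A)|$. For the other term, let $f(j)=P^j(A)$. Then
\[
\big|f(j)-f(n)-(j-n)\big(f(n+1)-f(n)\big)\big|\leqslant C(j-n)^2/n^2\qquad\text{for all }j\geqslant0.
\]
For $j\geqslant n/2$ this follows from the second inequality in \eqref{eq:diff}. For $j<n/2$ it follows from the first, because the left-hand side is then at most $C$ while $(j-n)^2/n^2\geqslant1/4$. Averaging over a Poisson variable $j$ with mean $n$ removes the linear term and gives $|e(nP)(A)-P^n(A)|\leqslant C/n$. \hfill$\square$

\end{document}
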